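\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Alt}{\operatorname{Alt}}

\begin{document}

\title{Splittings of finitely presented groups and unstable actions on real trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely presented group which has no splittings, and which acts on an $\R$--tree with finite arc stabilisers and no global fixed point. Thus the splitting theorem of Rips, Bestvina and Feighn is false without its stability hypothesis. We also give a torsion free finitely presented group with a small action on an $\R$--tree and no small splitting.
\end{abstract}

\maketitle

We begin with the topological picture behind the problem considered here. A simple closed geodesic on a closed hyperbolic surface is dual to an action of the fundamental group on a simplicial tree, and hence to a splitting of that group. A measured lamination is dual in the same way to an action on an $\R$--tree. The second kind of object always produces one of the first kind. One carries the lamination on a train track and perturbs the weights until they are rational. This paper is about whether there is an analogous statement for all finitely presented groups.

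The algebraic theory of simple curves is well understood. Scott and Swarup \cite[Theorem 2.8]{SS} showed that if $G$ and $H$ are finitely generated, and a non-trivial $H$--almost invariant subset of $G$ has self-intersection number zero, then $G$ splits over a subgroup commensurable with $H$. They order the translates of the set and prove that the order is discrete, so that a construction of Dunwoody \cite{D1} gives a simplicial tree. When discreteness is replaced by a transverse measure one has an $\R$--tree instead, and the corresponding problem is to find a splitting over a subgroup related to the arc stabilisers. Shalen \cite{Sh1,Sh2} asked whether a finitely generated group which acts on an $\R$--tree without a global fixed point must split. He also asked whether an action with small arc stabilisers can be replaced by a simplicial one with small edge stabilisers. Here a group is \emph{small} if it has no free subgroup of rank two.

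The main positive result is the theorem of Rips, in the form proved by Bestvina and Feighn \cite[Theorem 9.5]{BF}. It implies that a finitely presented group with a non-trivial minimal action on an $\R$--tree with small arc stabilisers splits over a small subgroup, provided that the action is \emph{stable}. This means that every arc contains an arc all of whose subarcs have the same stabiliser. Sela \cite{Se} and Guirardel \cite{G2} proved versions for finitely generated groups, again under chain conditions on arc stabilisers.

For finitely generated groups some such condition is needed. Dunwoody \cite{D2,D3} used infinite sequences of folds to construct unstable actions with finite arc stabilisers, and Minasyan \cite{M} constructed such an action of a finitely generated group with no splittings. These groups are not finitely presented, as each stage of the folding imposes a new relation. This left open whether stability is needed in the setting of Rips' theorem itself. Our main result shows that it is, in a strong sense.

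\medskip
\noindent\textbf{Theorem \ref{main}.} \emph{There is a finitely presented group $G$ which acts on an $\R$--tree with finite arc stabilisers and no global fixed point, and which does not split over any subgroup.}
\medskip

In particular, this small action is not a limit of simplicial actions, in contrast with Guirardel's theorem for stable actions \cite{G1}. The theorem is also incompatible with the statement, in the preprint \cite{D4}, that a finitely presented group with a non-trivial action on an $\R$--tree always splits.

As in the work of Dunwoody and Minasyan, we start from a folding sequence in which the edges shrink and their finite stabilisers $E_n$ grow. The new idea is to arrange that $E_{n+3}$ is generated by two conjugates of $E_{n+1}$. This has the effect that all but finitely many of the relations imposed by the folding are consequences of relations in one finitely generated point stabiliser. We then use Higman's embedding theorem and small cancellation theory to replace that stabiliser by a finitely presented quotient, without destroying the tree.

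Torsion plays a large part in this construction, but it is not the reason why Rips' theorem fails. Our second result, Theorem \ref{torsionfree}, gives a torsion free finitely presented group which has a non-trivial action with small arc stabilisers, and no splitting over a small subgroup.

In section 1, we fix our terminology, construct the groups $E_n$, and prove the relative finite presentation just described. Section 2 contains the proof of Theorem \ref{main}. In section 3, we give the torsion free example and mention a case which remains open.

\section{Preliminaries}

An \emph{arc} in an $\R$--tree is a segment with distinct endpoints, and its \emph{stabiliser} is the group which fixes it pointwise. A \emph{direction} at a point $p$ is a component of the complement of $p$. A subtree has a given direction at $p$ if it contains $p$ and meets that component.

A group has \emph{property FA} if each of its actions without inversions on a simplicial tree fixes a vertex. Such a group has no splittings. We will use the following facts from \cite[I.6.5]{Serre}. If $g$, $h$ and $gh$ each fix a point of a tree, then $g$ and $h$ have a common fixed point. Finitely many subtrees which meet in pairs have a common point. A finitely generated group, each element of which fixes a point, has a global fixed point.

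Both of our trees will be obtained as limits. Consider a directed system of groups $\Gamma_i$ acting on $\R$--trees $T_i$, with equivariant maps which do not increase distances. The limit of the distances is a pseudometric on the direct limit of the $T_i$. The associated metric space $T_\infty$ is path connected and $0$--hyperbolic. Thus it is an $\R$--tree, as is its completion, and the direct limit $\Gamma_\infty$ acts on both.

A \emph{height function} is a compatible family of maps $T_i\to\R$ which do not increase distances, and which are equivariant for some isometric action of $\Gamma_\infty$ on $\R$. An arc is \emph{monotone} if the height function is isometric on it. A monotone arc embeds isometrically in all later trees and in $T_\infty$, and we use the same name for all of its images.

\begin{lemma}\label{limit}
Let $\alpha$ be a monotone arc in $T_i$, and let $\alpha'$ be an arc in its interior. If $g\in\Gamma_\infty$ fixes $\alpha$ in $T_\infty$, then for all large $j$ it is represented by an element of $\Gamma_j$ which fixes $\alpha'$ in $T_j$.
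\end{lemma}

\begin{proof}
Let $\epsilon$ be the distance from $\alpha'$ to the endpoints of $\alpha$. For large $j$, a representative of $g$ moves each endpoint of $\alpha$ by less than $\epsilon$ in $T_j$, so that it maps $\alpha'$ into $\alpha$. As $g$ fixes an interval of $\R$, it preserves heights. Hence the representative fixes $\alpha'$.
\end{proof}

Next we construct the finite groups which will be our arc stabilisers.

\begin{proposition}\label{chain}
There is a computable sequence of finite groups $1=E_0<E_1<E_2<\cdots$, with $E_1=\Alt(7)$, and of involutions $z_{n+3}\in E_{n+3}$, such that the following hold for each $n\geq0$, where $z=z_{n+3}$.
\begin{enumerate}
\item $z$ centralises $E_n$.
\item $E_{n+3}$ is generated by $E_{n+1}$ and $zE_{n+1}z$.
\item If $1\leq k\leq4$, and $e_0,\ldots,e_k\in E_{n+2}$, and none of $e_1,\ldots,e_{k-1}$ lies in $E_n$, then $e_0ze_1z\cdots ze_k\neq1$.
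\end{enumerate}
\end{proposition}

\begin{proof}
For $n\geq1$, the group $E_n$ will be the alternating group of a finite set $\Omega_n$. We will arrange that, as an $E_n$--set, $\Omega_{n+1}$ consists of at least one free orbit, at least three copies of $\Omega_n$, and exactly six fixed points. Start with $|\Omega_1|=7$ and any such $\Omega_2$. As $E_n$ is perfect, it acts on $\Omega_{n+1}$ by even permutations.

Suppose that $B=E_n$, $A=E_{n+1}$ and $C=E_{n+2}$ have been constructed. In $\Omega_{n+1}$ we have six points $f_1,\ldots,f_6$ fixed by $B$, and a free $B$--orbit disjoint from them, which we call the \emph{socket}. (This is also true when $n=0$.)

Let $U$ be the set of elements of the amalgam $C*_B(B\times\langle z\mid z^2\rangle)$ which can be written with at most four letters $z$. This is a finite free $C$--set under left multiplication. For a large integer $m$, let $\Omega=\Omega_{n+3}$ be the union of $U$, of $m$ copies of $\Omega_{n+2}$, and of six points fixed by $C$. Each $A$--orbit in $\Omega$ is free, or a point, or a copy of $\Omega_{n+1}$. We call those of the last kind \emph{hubs}. There are $qm$ hubs, where $q\geq3$ is independent of $m$. By Dirichlet's theorem, we can assume that $p=3qm+1$ is prime.

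We define an involution $z$ of $\Omega$ which commutes with $B$. On $U\cap zU$ it is left multiplication by $z$. This already ensures (3), as one sees by applying the given word to $1\in U$. Call the other $B$--orbits in $U$ \emph{loose}. We now interchange further pairs of $B$--orbits, equivariantly, as follows.
\begin{enumerate}
\item[(a)] Order the hubs, and interchange $f_2$ in each hub with $f_1$ in the next. Interchange $f_3$ in the first hub with one fixed point of $A$.
\item[(b)] Interchange each of the other $6m+5$ fixed points of $A$ with one of the $3qm$ points $f_4$, $f_5$, $f_6$ of the hubs.
\item[(c)] In each copy of $\Omega_{n+2}$, order the free $A$--orbits. Interchange a $B$--orbit in each with a $B$--orbit in the next, and interchange a $B$--orbit in the last with the socket of a hub in the same copy. No $B$--orbit need be used twice, as $|A:B|\geq2$.
\item[(d)] Interchange each loose orbit with a socket which was not used in (c).
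\end{enumerate}
There is room for all this if $m$ is large. If necessary, interchange two of the points left over in (b), so as to make $z$ even. Let $z$ fix all remaining points.

The group $\langle A,z\rangle$ is transitive on $\Omega$. For (a)--(c) connect all points outside $U$. In the amalgam, the orbits of $\langle A,z\rangle$ are infinite, so every point of $U$ is connected to a loose orbit, and we can use (d).

Let $h\in A$ be the $3$--cycle $(f_1f_2f_3)$. Let $\Delta$ consist of the points $f_1$, $f_2$, $f_3$ of all the hubs, and the fixed point used in (a). Then $\Delta$ has $p$ points and is invariant under $h$ and $z$. The transpositions in (a) join the cycles of $h$ on $\Delta$ in the pattern of a tree, so $hz$ acts on $\Delta$ as a $p$--cycle. Outside $\Delta$, the element $h$ moves only points of free $A$--orbits. Hence every other orbit of $\langle h,z\rangle$ has at most $\max(|\Omega_{n+2}|,2|U|)$ points, which is less than $p$ for large $m$. It follows that some power of $hz$ is a $p$--cycle with support $\Delta$.

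Now consider a system of blocks for $\langle A,z\rangle$, with more than one point in each block. A cycle of prime length must preserve every block, so $\Delta$ lies in one block. As $A$ is primitive on each hub, this block contains all the hubs. It is therefore preserved by $A$ and by $z$, and so equals $\Omega$. Thus $\langle A,z\rangle$ is primitive. By Jordan's theorem \cite[Theorem 3.3E]{DM}, a primitive group containing a cycle of prime length $p\leq|\Omega|-3$ contains $\Alt(\Omega)$. Hence $\langle A,z\rangle=\Alt(\Omega)$, and we take this group to be $E_{n+3}$. The subgroup $\langle A,zAz\rangle$ has index at most two, which proves (2). Each step is a finite construction, so the sequence can be taken to be computable.
\end{proof}

We let $E$ denote the union of the groups $E_n$. Note that (1) and (3) give
\begin{equation}\label{meet}
E_{n+2}\cap z_{n+3}E_{n+2}z_{n+3}=E_n .
\end{equation}
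Define subgroups of $E$ by $F_n^0=E_n$ and $F_n^{k+1}=z_{n+3}F_{n+2}^kz_{n+3}$. By (1) and induction, they increase with $k$. Let $F_n$ denote their union.

\begin{lemma}\label{malnormal}
Let $e\in E_{n+2}-E_n$ and $f,f'\in F_n$. If $fef'$ lies in $E_{n+2}$, then $f$ and $f'$ lie in $E_n$. In particular, $F_n\cap E_{n+2}=E_n$.
\end{lemma}

\begin{proof}
We prove this for $f,f'\in F_n^k$ and all $n$, by induction on $k$. The case $k=0$ is trivial. For $k>0$, write $z=z_{n+3}$ and $e'=fef'$. The elements $g=zfz$ and $g'=zf'z$ lie in $F_{n+2}^{k-1}$. By \eqref{meet}, $zez$ lies in $E_{n+4}-E_{n+2}$, and $g(zez)g'=ze'z$ lies in $E_{n+4}$. By induction, $g$ and $g'$ lie in $E_{n+2}$.

Now apply Proposition \ref{chain}(3) to the equation $gzezg'ze'^{-1}z=1$. If $e'$ lay in $E_n$, the equation would become $gzez(g'e'^{-1})=1$, which is impossible. Hence $g'$ lies in $E_n$, and so $f'=g'$ does also. It follows that both $f$ and $zfz$ lie in $E_{n+2}$, so that $f\in E_n$ by \eqref{meet}. For the last statement, take $f=e^{-1}$ and $f'=1$.
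\end{proof}

We can now define the two groups with which we will work. In these presentations $n$ runs over the non-negative integers.
\begin{align*}
H&=\langle E,\ c_n \mid [c_n,E_n]=1,\ \ c_nc_{n+1}=z_{n+3}\rangle,\\
\Gamma&=\langle E,\ y_n \mid y_n^2=1,\ \ [y_n,E_n]=1,\ \ y_{n+3}=y_{n+1}y_ny_{n+1}z_{n+3}\rangle .
\end{align*}
We write $c$ for $c_0$. Note that each $c_n$ lies in $Ec^{\pm1}E$.

\begin{lemma}\label{H}
The group $H$ is finitely generated and recursively presented. It is an HNN extension of $E$ with stable letter $c$, in which $cF_1c^{-1}=F_0$.
\end{lemma}

\begin{proof}
As $c_{n+1}$ centralises $E_{n+1}$, we have $z_{n+3}E_{n+1}z_{n+3}=c_nE_{n+1}c_n^{-1}$. Thus a subgroup which contains $E_{n+2}$ and $c_n$ also contains $E_{n+3}$, by Proposition \ref{chain}(2), and so contains $c_{n+1}$. Hence $E_2$ and $c$ generate $H$. The given relations are recursively enumerable.

Put $a_k=z_4z_6\cdots z_{2k+2}$ and $b_k=z_3z_5\cdots z_{2k+1}$, so that $c=b_kc_{2k}a_k^{-1}$. The relation $[c_n,E_n]=1$ follows from $[c_{n+1},E_{n+1}]=1$, so we need it only for even $n$. After eliminating the $c_n$ with $n>0$, the relations say that $c$ conjugates $a_kea_k^{-1}$ to $b_keb_k^{-1}$ for $e\in E_{2k}$. By Proposition \ref{chain}(1), these isomorphisms extend one another. Their domains have union $F_1$ and their images have union $F_0$.
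\end{proof}

Let $D_n=E_n\times\langle y_n\mid y_n^2\rangle$, and let
\[
\Gamma_n=D_n*_{E_n}D_{n+1}*_{E_{n+1}}D_{n+2}.
\]
There is a homomorphism $\Gamma_n\to\Gamma_{n+1}$ which is the identity on $D_{n+1}$ and $D_{n+2}$ and sends $y_n$ to $y_{n+1}y_{n+3}z_{n+3}y_{n+1}$. The direct limit of these groups is $\Gamma$. In particular, $E$ embeds in $\Gamma$.

The next result is the key to the paper. Its second part says that $\Gamma$ is finitely presented relative to $H$.

\begin{proposition}\label{presentation}
Sending $c_n$ to $y_{n+1}y_ny_{n+2}$ defines an embedding of $H$ in $\Gamma$. Further,
\[
\Gamma=\langle H,\ y_0,y_1,y_2\mid y_i^2=1 \text{ and } [y_i,E_i]=1 \text{ for } i\leq2,\ \ y_1y_0y_2=c\rangle .
\]
\end{proposition}

\begin{proof}
The group $H$ is the direct limit of the HNN extensions $H_n=\langle E_{n+2},c_n\mid[c_n,E_n]=1\rangle$, and the given formula defines compatible maps $H_n\to\Gamma_n$. Regard $\Gamma_n$ as the amalgam over $E_n$ of $D_n$ and $\langle D_{n+1},D_{n+2}\rangle$. In the image of a reduced word of $H_n$, consecutive letters $y_n$ are separated by elements $y_iey_j$, where $i,j\in\{n+1,n+2\}$ and $e\in E_{n+2}$, and where $e\notin E_n$ if $i=j$. None of these elements lies in $E_n$. Thus each $H_n\to\Gamma_n$ is injective, and so is $H\to\Gamma$.

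Now work in the group given by the displayed presentation, and define $y_{n+3}=y_{n+1}y_ny_{n+1}z_{n+3}$. We must derive all the relations of $\Gamma$. Suppose inductively that $y_i^2=1$ and $[y_i,E_i]=1$ for $i\leq n+2$, and that $y_{n+1}y_ny_{n+2}=c_n$. Write $y=y_{n+3}$ and $z=z_{n+3}$. Then
\[
y_{n+2}y_{n+1}y=y_{n+2}y_ny_{n+1}z=c_n^{-1}z=c_{n+1}.
\]
It follows that $y$ centralises $E_{n+1}$. As $(yz)^2=1$, we have $zyz=y^{-1}$, so $y$ also centralises $zE_{n+1}z$. By Proposition \ref{chain}(2), $y$ centralises $E_{n+3}$. In particular it commutes with $z$, so $y=y^{-1}$. This completes the induction.
\end{proof}

\section{Finite arc stabilisers}

We will say that an element of $H$ is \emph{short} if it lies in $E$, in $Ec^{\pm1}E$ or in $Ec^{\pm1}Ec^{\pm1}E$, where the signs are independent. We come now to our main result.

\begin{theorem}\label{main}
There is a finitely presented group $G$ which acts on an $\R$--tree with finite arc stabilisers and no global fixed point, and which does not split over any subgroup.
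\end{theorem}

\begin{proof}
Proposition \ref{quotient} below provides a normal subgroup $R$ of $H$ which contains no non-trivial short element, such that $\overline H=H/R$ is finitely presented, has property FA, and is generated by the images of $E$ and $cEc^{-1}$. Let $G$ be the quotient of $\Gamma$ by the normal closure of $R$. Proposition \ref{presentation} shows that $G$ is finitely presented. Proposition \ref{filling} below shows that it has the required action. It remains to show that $G$ has property FA.

Let $G$ act without inversions on a simplicial tree, and let $Z$ be the non-empty subtree fixed by $\overline H$. For a vertex $v$ of $Z$, write $d_n(v)=d(v,y_nv)$. As $c_n$ fixes $v$, we have
\[
y_ny_{n+1}v=y_{n+2}v,\qquad y_{n+1}y_nv=c_ny_{n+2}v.
\]
In particular, the triangle with vertices $v$, $y_nv$, $y_{n+1}v$ has sides of lengths $d_n(v)$, $d_{n+1}(v)$ and $d_{n+2}(v)$.

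Suppose that $d_n(v)>0$, and let $e_n$ be the first edge of $[v,y_nv]$. We claim that $E$ fixes $e_n$. If $e_n$ is not the first edge of $[v,y_{n+1}v]$, then $v$ lies in $[y_nv,y_{n+1}v]$. Applying $y_n$, we see that $y_nv$ lies in $[v,y_{n+2}v]$. Thus $e_n$ equals $e_{n+1}$ or $e_{n+2}$, and so it equals $e_k$ for infinitely many $k$. As $E_k$ fixes both $v$ and $y_kv$, the claim follows.

Now suppose that $d_n(v)<d_{n+1}(v)+d_{n+2}(v)$. Then the two sides of the triangle at $y_{n+1}v$ start with the same edge. Applying $y_{n+1}$ gives $e_{n+1}=c_ne_{n+2}$. This edge is fixed by $E$ and by $c_nEc_n^{-1}$. These groups generate a conjugate of $\langle E,cEc^{-1}\rangle$ in $H$, so the edge lies in $Z$. The involution $y_{n+1}$ fixes the midpoint of $[v,y_{n+1}v]$, which is a vertex. Hence moving $v$ across $e_{n+1}$ decreases $d_{n+1}(v)$ by $2$, and it increases $d_n(v)$ by at most $2$.

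Let $\sigma_n$ be the minimum of $d_n+d_{n+1}$ on the vertices of $Z$. Choose a vertex $v$ which realises this minimum, with $d_{n+1}(v)$ as small as possible. By the preceding paragraph, $d_n(v)=d_{n+1}(v)+d_{n+2}(v)$. Hence
\[
\sigma_{n+1}\leq d_n(v)=\sigma_n-d_{n+1}(v).
\]
As the $\sigma_n$ are non-negative integers, it follows that $y_n$ fixes a vertex of $Z$ for all large $n$.

For such $n$, each of $y_{n+1}c_n$ and $y_{n+2}$ fixes a vertex of $Z$. Their product is the involution $y_n$, so their fixed trees meet, and therefore meet in $Z$. Thus $\overline H$, $y_{n+1}$ and $y_{n+2}$ have a common fixed vertex. They generate $G$, because $y_k=y_{k+1}c_ky_{k+2}$ for all $k$. Hence $G$ has property FA.
\end{proof}

The rest of this section supplies the two propositions used above. First we need an action of $\Gamma$. Let $\lambda=(\sqrt5-1)/2$ and $\ell_n=\lambda^n$, so that $\ell_n=\ell_{n+1}+\ell_{n+2}$.

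\begin{lemma}\label{tree}
The group $\Gamma$ acts on an $\R$--tree $Y$ with a point $x$, such that the arcs $J_n=[x,y_nx]$ have the following properties.
\begin{enumerate}
\item $J_n$ has length $\ell_n$ and contains $J_{n+1}$. The translates of $J_0$ cover $Y$, and any two are joined by a finite chain of translates in which consecutive terms share an arc.
\item All arc stabilisers are finite.
\item The stabiliser of $x$ is $H$, and it is transitive on the directions at $x$. The direction $\delta$ of $J_0$ at $x$ has stabiliser $E$.
\item If $x$ lies in the interior of a translate of $J_0$, then the two directions of that translate at $x$ are $h\delta$ and $hc\delta$, for some $h\in H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T_n$ be the Bass--Serre tree of $\Gamma_n$. It has a fundamental path with vertices $m_n$, $m_{n+1}$, $m_{n+2}$, where $m_i$ has stabiliser $D_i$. Give the edge $I_i=[m_i,m_{i+1}]$ the length $\ell_{i+2}/2$. Define an equivariant map $T_n\to T_{n+1}$ by sending $I_{n+1}$ to itself and sending $I_n$ isometrically onto $y_{n+1}(I_{n+1}\cup I_{n+2})$, with $m_n$ going to $y_{n+1}m_{n+3}$. This is possible because $D_n$ maps into $y_{n+1}D_{n+3}y_{n+1}$.

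The group $\Gamma$ acts on $\R$, with $E$ acting trivially and $y_n$ acting by $t\mapsto\ell_n-t$. Giving $m_i$ the height $\ell_i/2$, and extending linearly over edges, defines a height function. The path through $m_0,m_1,m_2,\ldots$ is monotone, so it converges in the completion of the limit tree to a point $x$ of height $0$.

As $y_n$ fixes $m_n$ and $y_nx$ has height $\ell_n$, the arc $J_n$ is monotone of length $\ell_n$, with midpoint $m_n$. The group $E_n$ fixes $m_i$ for $i\geq n$. Hence it fixes $x$, and it fixes $J_n$. The distance $d(x,c_nx)$ is independent of $n$ and is at most $3\ell_n$, so it is zero. Thus $H$ fixes $x$. It follows that $y_{n+1}x=y_ny_{n+2}x$. This point is at distance $\ell_{n+1}$ from $x$ and $\ell_{n+2}$ from $y_nx$, so
\begin{equation}\label{subdivide}
J_n=J_{n+1}\cup y_nJ_{n+2}.
\end{equation}
Let $Y$ be the union of the translates of $J_0$. Each generator $g$ of $\Gamma$ has the property that $gJ_0\cap J_0$ is an arc. Thus $Y$ is a subtree, and (1) holds.

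To prove (2), we first note that
\begin{equation}\label{two}
y_kE_{k+1}y_k\cap y_{k+1}E_{k+2}y_{k+1}=E_k .
\end{equation}
For conjugation by $y_{k+1}$ takes the left side to $z_{k+3}E_{k+1}z_{k+3}\cap E_{k+2}$, which equals $E_k$ by \eqref{meet}. Fix $j$. For $i\leq j+1$, let $S_i$ be the image in $\Gamma$ of the stabiliser of $I_i$ in $T_j$. We claim that $S_i\subset y_{i+1}E_{i+2}y_{i+1}$. If $i$ is $j$ or $j+1$, then $S_i=E_i$ and this is clear. For smaller $i$, we have $I_i=y_{i+1}(I_{i+1}\cup I_{i+2})$ in $T_j$, and the claim follows from \eqref{two} by downward induction. A further use of \eqref{two} gives $S_{n-1}\cap S_n\subset E_n$ for $1\leq n\leq j$.

Let $n\geq2$. The heights on $I_{n-1}\cup I_n$ lie strictly between $0$ and $\ell_n$. Hence this arc lies in the interior of a monotone subarc of $I_{n-2}\cup\cdots\cup I_{n+1}$ whose image in $Y$ is contained in $J_n$. Lemma \ref{limit} now shows that the stabiliser of $J_n$ is $E_n$. By \eqref{subdivide}, every arc of $Y$ contains a translate of $J_n$ for some $n\geq2$. This proves (2), and also shows that $\delta$ has stabiliser $E$.

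Next we show that if $p\in\Gamma x$ is an interior point of $J_0$, then the pair of directions of $J_0$ at $p$ is a translate of $\{\delta,c\delta\}$. At the point $y_{n+1}x$, the directions of $J_n$ are $y_{n+1}\delta$ and $y_{n+1}c_n\delta$, and this pair is of the required kind. Now let $p\in\Gamma x$ be any interior point of $J_n$. Its height is $u\ell_n$, where $u\in\Z[\lambda]$ and $0<u<1$. If $u=\lambda$, then $p=y_{n+1}x$. Otherwise $p$ or $y_np$ is an interior point of $J_{n+1}$, and we repeat the argument with $u$ replaced by $u/\lambda$ or $(1-u)/\lambda$.

This process ends. For the Galois conjugate $u'$ of $u$ is replaced by a number of modulus at most $\lambda|u'|+\lambda$, so eventually $|u'|<2$. If $u=a+b\lambda$, then $u-u'=b\sqrt5$, so that $|b|\leq1$. Thus $u$ is $\lambda$ or $\lambda^2$, and the next step takes $\lambda^2$ to $\lambda$.

Finally, suppose that a translate of $J_0$ meets one of the components $h\delta$ of $Y-\{x\}$, with $h\in H$. If it has $x$ in its interior, then its directions at $x$ are $g\delta$ and $gc\delta$ for some $g\in\Gamma$. One of these is $h\delta$, so $g\in H$, because $\delta$ has stabiliser $E$. Thus in any case the translate meets only directions in $H\delta$. Using the chains in (1), we see that every direction at $x$ lies in $H\delta$. Both (3) and (4) follow.
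\end{proof}

The next result is a version for $\R$--trees of the familiar fact that one can divide by sufficiently large rotations; compare \cite{DGO}. The points about which we rotate are dense, so we give a direct proof.

\begin{proposition}\label{filling}
Let $R$ be a normal subgroup of $H$ containing no non-trivial short element, and let $N$ be its normal closure in $\Gamma$. Then $Y/N$ is an $\R$--tree, on which $\Gamma/N$ acts with finite arc stabilisers and no global fixed point.
\end{proposition}

\begin{proof}
Put $R_p=gRg^{-1}$ if $p=gx$, and $R_p=1$ if $p\notin\Gamma x$. Call an arc \emph{legal} if it lies in a translate of $J_0$. Call two directions at $p$ \emph{adjacent} if they are the two directions of some legal arc at $p$. Parts (3) and (4) of Lemma \ref{tree}, with the hypothesis on $R$, give the following fact.
\begin{enumerate}
\item[$(*)$] If $1\neq r\in R_p$ and $\eta$ is a direction at $p$, then $\eta$ and $r\eta$ are distinct, are not adjacent, and are not adjacent to a common direction.
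\end{enumerate}

Call a subtree $Z$ \emph{reduced} if, at each of its points $p$, its directions lie in distinct $R_p$--orbits. Legal arcs are reduced. For reduced $Z$, let $N_Z$ be the group generated by the $R_p$ with $p\in Z$. Consider $g=r_1\cdots r_k$, where $1\neq r_i\in R_{p_i}$, the points $p_i$ lie in $Z$, and $p_i\neq p_{i+1}$. For $a,b\in Z$, the path
\[
[a,p_1]\cup r_1[p_1,p_2]\cup r_1r_2[p_2,p_3]\cup\cdots\cup g[p_k,b]
\]
does not backtrack, so it is the segment $[a,gb]$. Hence $d(a,gb)\geq d(a,b)$, and $gb=a$ only if $a=b$ and $g\in R_a$. Also $N_ZZ$ is a subtree. Each of its arcs is made up of finitely many arcs in translates of $Z$, and it \emph{switches} from one translate to the next by an element of some $R_p$.

Suppose that $Z$ is a reduced subtree which is a finite union of legal arcs, and that $\alpha$ is a legal arc with an endpoint in $N_ZZ$. We claim that $Z$ can be enlarged, keeping these properties, so that $\alpha\subset N_ZZ$. At a point where $\alpha$ switches, its directions are, up to translation, $\eta_1$ and $r\eta_2$, where $\eta_1$ and $\eta_2$ are directions of $Z$ at a point $p$ and $1\neq r\in R_p$. By $(*)$, the directions $\eta_1$ and $\eta_2$ are neither equal nor adjacent. There are only finitely many points at which $Z$ has two such directions, so the distance between consecutive switches is bounded below. Thus $\alpha$ switches finitely many times, and $\alpha\cap N_ZZ$ is closed.

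If this intersection is not all of $\alpha$, then after translating by $N_Z$, the rest of $\alpha$ is a legal arc $\alpha'$ which meets $N_ZZ$ only in its initial point $p\in Z$. Its direction at $p$ is not in the $R_p$--orbit of a direction of $Z$. So $Z\cup\alpha'$ is reduced, which proves the claim.

By Lemma \ref{tree}(1), we can cover $Y$ by a sequence of legal arcs, starting with any given one, such that each later arc has an endpoint in an earlier one. Applying the claim repeatedly and taking the union, we obtain a reduced subtree $Z$ which contains the given arc and satisfies $N_ZZ=Y$. Then $N_Z=N$, and $Z$ maps isometrically onto $Y/N$ with its quotient metric. Hence $Y/N$ is an $\R$--tree, and every legal arc embeds isometrically in it.

Any arc of $Y/N$ contains the image of a legal arc $\alpha\subset Z$. Suppose that $g\in\Gamma$ fixes this image. Then the legal arc $g\alpha$ is made up of $N$--translates of consecutive subarcs of $\alpha$. The two directions of $\alpha$ at any interior point are adjacent, so $(*)$ shows that $g\alpha$ has no switches. Hence $g$ agrees on $\alpha$ with an element of $N$. Thus the stabiliser of the image of $\alpha$ is a quotient of the stabiliser of $\alpha$, and is finite.

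Lastly, $J_0$ embeds in $Y/N$, and $y_0$ and $y_1$ reverse the images of $J_0$ and $J_1$. A point fixed by $y_0$ has $m_0$ as its nearest point on $J_0$, and a point fixed by $y_1$ has $m_1$ as its nearest point. So there is no global fixed point.
\end{proof}

It remains to find $R$. We will use small cancellation theory over an amalgamated free product \cite[Theorem V.11.2]{LS}. If a symmetrised set of relators satisfies $C'(1/6)$, then every non-trivial element of its normal closure has more than half as many syllables as some relator. The use of torsion relators to obtain property FA goes back to Pride \cite{P}.

\begin{proposition}\label{quotient}
There is a normal subgroup $R$ of $H$, containing no non-trivial short element, such that $H/R$ is finitely presented, has property FA, and is generated by the images of $E$ and $cEc^{-1}$.
\end{proposition}

\begin{proof}
Let $M$ be a second copy of $H$, and form the double $H*_{F_0}M$. It is finitely generated and recursively presented. By Higman's theorem \cite{Hi}, it embeds in a finitely presented group $L$. In $L$ we have $H\cap M=F_0$, and
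\begin{equation}\label{rigid}
\text{if } e,e'\in E_2-\{1\},\ m,m'\in M \text{ and } me=e'm', \text{ then } m=m'=1 \text{ and } e=e'.
\end{equation}
For $e$ and $e'$ lie outside $F_0$ by Lemma \ref{malnormal}, so normal forms in the double show that $m,m'\in F_0$. We can then apply Lemma \ref{malnormal} with $n=0$.

Let $\langle b\rangle$ be infinite cyclic, and put
\[
Q=L*_M(M\times\langle b\rangle)=\langle L,b\mid[b,M]=1\rangle .
\]
This is finitely presented, as $M$ is finitely generated. As $b$ centralises $F_0=cF_1c^{-1}$, there is a homomorphism $\psi\colon H\to Q$ which is the identity on $E$ and sends $c$ to $bc$. Since $H\cap M=F_0$, it takes reduced words in $c$ to reduced words in $b$. Thus $\psi$ is injective, and it takes short elements to elements with at most five syllables.

Choose $\xi\in E_1$ of order $7$. By Lemma \ref{malnormal}, $F_1\neq E$, so we can choose $u\in cEc^{-1}-F_0$. Then $u\notin M$, and $v=\psi(u)=bub^{-1}$ has finite order. Let $t_1,\ldots,t_k$ consist of $\xi b\xi$ and a finite generating set of $L$ disjoint from $M$. These elements generate $Q$. For a large integer $s$, choose $k$ sequences $(a_{i1},\ldots,a_{is})$ of ones and twos, such that no block of $\lfloor s/30\rfloor$ consecutive terms occurs twice, either in one sequence or in two of them. Randomly chosen sequences have this property when $s$ is large. Consider the cyclically reduced words
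\[
r_0=(\xi^3v)^{s+1},\qquad r_i=t_i\,v\xi^{a_{i1}}v\xi^{a_{i2}}\cdots v\xi^{a_{is}}v\quad(1\leq i\leq k).
\]
Each has $4s+4$ or $4s+6$ syllables. We claim that their symmetrised closure satisfies $C'(1/6)$.

Suppose that two of its members $r$ and $r'$ have a common initial segment with at least $2s/3$ syllables. Discard the ends of this segment and the syllables which come from the $t_i$. We are left with a run of at least $s/5$ consecutive syllables $\sigma_j$ from one of the cyclic words $r_i^{\pm1}$, matched with a run $\sigma'_j$ from another, in the sense that $m_{j-1}\sigma_j=\sigma_j'm_j$ for some elements $m_j$ of $M$.

A syllable $b^{\pm1}$ can be matched only with an equal syllable. The powers of $\xi$ are the syllables which follow $b^{-1}$, so they are matched with one another. By \eqref{rigid}, matched powers of $\xi$ are equal, and the neighbouring $m_j$ are trivial. There are at least $s/25$ such powers, and the exponents $\pm1,\pm2,\pm3$ are distinct modulo $7$. Hence the two runs come from the same word at the same position, or from $r_0^{\pm1}$ at positions which differ by a period. As the neighbouring $m_j$ are trivial, $r$ and $r'$ are conjugates of the same cyclic permutation by the same element. Thus $r=r'$, which proves the claim.

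Let $\overline H$ be the quotient of $Q$ by these relators, and let $R$ be the kernel of $H\to Q\to\overline H$. The small cancellation theorem shows that $R$ contains no non-trivial short element. The group $\overline H$ is finitely presented, and the relators $r_1,\ldots,r_k$ show that it is generated by $\xi$ and $v$. So $\langle E,cEc^{-1}\rangle$ maps onto it. Finally, $\overline H$ is generated by $\xi^3$ and $v$, and each of $\xi^3$, $v$ and $\xi^3v$ has finite order. Hence $\overline H$ has property FA.
\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{remark}
The proof of Proposition \ref{filling} shows that $H\cap N=R$, so that $\overline H$ embeds in $G$. Also $L$ embeds in $\overline H$, and we are free to enlarge $L$. Thus $G$ can be chosen to contain any given finitely presented group.
\end{remark}

\section{A torsion free example}

If arc stabilisers are only required to be small, they can themselves be finitely presented groups with many self-embeddings, and there is a more direct construction.

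Let $\Lambda=\Z[\lambda]\cong\Z^2$. For a compact interval $I$ with endpoints in $\Lambda$, let $\Phi(I)$ be the group of piecewise linear homeomorphisms of $\R$ which are supported in $I$, with finitely many breakpoints, all in $\Lambda$, and with slopes which are powers of $\lambda$. We take $\Phi(I)$ to be trivial if $I$ is empty or a point. For non-degenerate $I$, we need the following known facts.

The groups $\Phi(I)$ are all conjugate by piecewise linear maps, and $\Phi(I)$ is transitive on the points of $\Lambda$ in the interior of $I$ \cite{BS}. They are torsion free, finitely presented \cite{Cl} and small \cite{BrS}. The commutator subgroup of $\Phi(I)$ is simple and non-abelian. The abelianisation is $\Z^2\oplus\Z_2$, where the factor $\Z^2$ records the slopes at the two endpoints \cite{BNR}.

If $I$ and $I'$ overlap in an interval, then $\Phi(I)$ and $\Phi(I')$ generate $\Phi(I\cup I')$. For by transitivity we can reduce to an element which fixes a point of $\Lambda$ inside the overlap, and such an element is a product of one element from each group.

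\begin{theorem}\label{torsionfree}
There is a torsion free finitely presented group which acts on an $\R$--tree with small arc stabilisers and no global fixed point, and which does not split over any small subgroup.
\end{theorem}

\begin{proof}
For $a\in\Lambda$, write $\Phi_a=\Phi([a,a+3])$. Let $P$ be the free product of the groups $\Phi_a$, with each pair identified along their intersection. Translation gives an action of $\Lambda$ on $P$, and our group is $G=P\rtimes\Lambda$.

First we show that $G$ is finitely presented. Consider the quotient of $\Phi_0*\Lambda$ by the relations which say that, for $a=1$ and $a=\lambda$, conjugation by $a$ agrees with translation on $\Phi([0,3-a])$. Finitely many relations suffice for this. Regard $a\Phi_0a^{-1}$ as a copy of $\Phi_a$. Then two copies agree on their intersection whenever their indices differ by $1$ or $\lambda$.

If $I$ has length at most $1$, the indices $a$ with $I\subset[a,a+3]$ are the points of $\Lambda$ in an interval of length at least $2$. Any two of them are joined, within that interval, by steps $\pm1$ and $\pm\lambda$. For as long as steps of both signs remain to be taken, one of them stays in the interval. Thus all the copies agree on $\Phi(I)$. Such groups $\Phi(I)$ generate the intersection of any two of the $\Phi_a$, so we have presented $G$.

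For a finite set $\Sigma=\{a_1<\cdots<a_k\}$ in $\Lambda$, let $P_\Sigma$ be the amalgam of $\Phi_{a_1},\ldots,\Phi_{a_k}$ along the intersections of consecutive terms. Let $T_\Sigma$ be its Bass--Serre tree, with fundamental domain isometric to $[a_1,a_k]$. These form a directed system with limit group $P$, so $G$ is torsion free. Projection to the fundamental domain is a height function. The group $G$ acts on the limit tree, which is the union of the translates of a copy of $\R$. As $\Lambda$ acts on this line by translations, there is no global fixed point.

An element which fixes an interval in this line preserves heights, so it lies in $P$. Choose an interior point $t\notin\Lambda$ of the interval. By Lemma \ref{limit}, the element lies in one of the edge groups $\Phi([a',a+3])$ with $a<t<a'$. The union of these groups is a directed union of small groups. Hence all arc stabilisers are small.

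On the other hand, $P$ is not small. For if $\Sigma$ contains $0$ and $10$, then $\Phi([0,1])$ and $\Phi([10,11])$ lie on opposite sides of an edge whose group is supported in $[5,8]$. So they generate their free product in each such $P_\Sigma$, and hence in $P$.

Now let $G$ act without inversions on a simplicial tree. If a small group contains a hyperbolic element, then it fixes an end or preserves a line \cite{CM}, and so it is not perfect. The square of any element of $\Phi([0,2])$ lies in the commutator subgroup of $\Phi([-\lambda,3-\lambda])$, which is small and perfect. Thus every element of $\Phi([0,2])$ fixes a vertex. As this group is finitely generated, it fixes a vertex $v$. If $I$ has length at most $1$, it follows that $\Phi(I)$ fixes $av$ for all $a$ in the set
\[
W_I=\{a\in\Lambda: I\subset[a,a+2]\}.
\]
This set consists of the points of $\Lambda$ in an interval of length at least $1$.

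Suppose that $\Lambda$ fixes a vertex, and let $w$ be the nearest such vertex to $v$. The differences of elements of $W_I$ generate $\Lambda$. Hence either $v=w$, or $w$ lies in $[av,a'v]$ for some $a,a'\in W_I$. In both cases $\Phi(I)$ fixes $w$. As the groups $\Phi(I)$ generate $P$, it follows that $G$ fixes $w$.

Otherwise $\Lambda$ acts by translations on a line, through a non-zero homomorphism to $\Z$. As $\lambda$ is irrational, this homomorphism is unbounded above and below on $W_I$. The convex hull of $W_Iv$ therefore contains the line. Thus $P$ fixes the line pointwise, and $G$ preserves it. We conclude that the edge group of any splitting of $G$ contains $P$, and so is not small.
\end{proof}

We end with a case which our methods do not settle. In both examples, it is essential that the stabiliser of an arc is generated by the stabilisers of longer arcs, and we arranged this using groups which are far from abelian. We do not know whether a finitely presented group which acts on an $\R$--tree with abelian arc stabilisers and no global fixed point must split over a small subgroup.

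\end{document}
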